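\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\annsection}[1]{\bigskip\stepcounter{section}\noindent{\bf \thesection. #1. }}
\newcommand{\annsubsection}[1]{\medskip\stepcounter{subsection}\noindent{\it \thesubsection. #1. }}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Com}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\Hess}{\mathop{\rm Hess}\nolimits}
\newcommand{\Test}{{\rm Test}}
\title{On Flows of BV Vector Fields via a Segment Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on an $RCD(K,\infty)$ space the continuity equation is well posed for time-dependent vector fields of bounded variation with bounded divergence. Such fields therefore have a unique regular Lagrangian flow. No dimension bound is needed.
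\end{abstract}

\annsection{Introduction}
A vector field on $\R^n$ with bounded divergence has a unique flow, in the almost everywhere sense, if it is of Sobolev class \cite{DL} or merely of bounded variation \cite{Am} (cf.\ \cite{Bo} for an earlier special case and \cite{Tr} for the Wiener space). Ambrosio and Trevisan \cite{AT} carried the Sobolev theorem over to $RCD(K,\infty)$ spaces, where it has become a basic tool (cf.\ \cite{GR,BS}). A calculus of BV functions is now available there as well \cite{BG,ABP}. To our knowledge, however, Ambrosio's BV theorem has had no counterpart, even in finite dimension or on Ricci limit spaces. Its proof convolves with strongly anisotropic kernels, whereas the natural mollifier of a metric measure space is the heat kernel. In this note we prove the BV theorem on every $RCD(K,\infty)$ space. The precise statement is in 3.6.

One step borrows from von Renesse's proof \cite{vR} of the segment inequality of Cheeger and Colding \cite{CC}. He integrates over a reversible family of connecting paths, estimates the half of each path on which a one-sided bound does not degenerate, and obtains the other half by exchanging the endpoints. The outcome is an $L^1$ estimate, which is the kind that survives for measures. We use this splitting for the divergence term in the heat flow interpolation of \cite{AT}. The interpolation bounds the commutator with the heat flow by the variation of the field, and the main work is to make this bound small. Where the derivative of the field is a pure shear, we average both endpoints of the path along a gradient flow. Everywhere else we show that the variation measure is asymptotically invariant under the heat flow, and we average over scales.

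The argument uses neither charts nor a rank-one theorem, and only the operator norm of the derivative enters. We do assume that the field and its divergence are square integrable and that the total variation is finite. We make no claim for fields of which only the symmetric derivative is a measure.

\annsection{Preliminary study: The commutator on Euclidean space}

This section only serves as orientation. Let $P_t=e^{t\Delta}$, let $b$ be a smooth, compactly supported, divergence free field on $\R^n$, and let $f,g$ be test functions. The classical commutator estimate writes $b(y)-b(x)$ as an integral of $Db$ over the segment from $x$ to $y$. If instead we differentiate $\int P_sg\;b\cdot\nabla P_{\ve-s}f$ in $s$ and integrate by parts, we find
\[
\int g\,b\cdot\nabla P_\ve f-\int P_\ve g\;b\cdot\nabla f
=\int_0^\ve\!\!\int (Db+Db^T)\nabla P_sg\cdot\nabla P_{\ve-s}f\,dx\,ds .
\]
Now $Db$ is sampled along a Brownian path whose endpoints are weighted by $g$ and $f$. Since $|\nabla P_sf|\le(2s)^{-1/2}\|f\|_\infty$, the right hand side is at most $\pi\|f\|_\infty\|g\|_\infty\int|Db|$.

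Uniqueness requires commutators that tend to zero, and for a measure $Db$ this bound does not provide them. Two model cases suggest a remedy.

Suppose first that $Db$ is spread out like Lebesgue measure. Then the identity $\int_0^\infty\|\nabla P_sf\|_2^2ds=\frac12\|f\|_2^2$ makes the right hand side small for most $\ve$ on a logarithmic scale.

Suppose next that $b=h(x_2)e_1$ is a shear. With $u=P_sg$ and $v=P_{\ve-s}f$ the integrand is $h'(x_2)(\partial_1u\,\partial_2v+\partial_2u\,\partial_1v)$. Averaging $g$ in $x_1$ over a length $L\sqrt\ve$ gains a factor $1/L$ in the first term, and averaging $f$ does the same for the second. These averages commute with $b\cdot\nabla$.

We shall see that, in a weak sense which needs no coordinates, almost every point is of one of these two types.

\annsection{BV vector fields on metric measure spaces with lower Ricci bounds}

\annsubsection{Calculus and bounded variation}

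Let $(X,d,m)$ be an $RCD(K,\infty)$ space, with $m$ of full support and finite on bounded sets. Integrals and norms refer to $m$ unless another measure is named. We put $\B=L^2\cap L^\infty$. All heat flow times are at most $1$, and $C$ denotes constants depending only on $K$.

We use the following facts from \cite{AGS1,AGMR,AGS2}. The heat flow $P_t$ is symmetric and is given at every point by a probability kernel which is absolutely continuous with respect to $m$. It maps bounded functions to Lipschitz functions, and $P_t\varphi\to\varphi$ pointwise as $t\to0$ for bounded continuous $\varphi$. For $f\in\B$ (with $f\in W^{1,2}$ in the first inequality),
\begin{equation}\label{be}
|\nabla P_tf|^2\le CP_t|\nabla f|^2,\qquad t|\nabla P_tf|^2\le CP_tf^2,\qquad
2\int_0^tP_{t-s}|\nabla P_sf|^2ds\le P_tf^2 .
\end{equation}
By the spectral theorem,
\begin{equation}\label{sp}
\sqrt t\,\|\nabla P_tf\|_2+t\|\Delta P_tf\|_2\le C\|f\|_2 ,
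\end{equation}
and the left hand side tends to $0$ with $t$, uniformly on compact subsets of $L^2$.

Let $\Test$ be the set of bounded Lipschitz $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$. By \cite{Sa,Gi} it is an algebra, it is dense in $W^{1,2}$, and it contains $P_t\B$ for $t>0$. For $u,v\in\Test$ one has $|\Hess u|\in L^2$, $\nabla u\cdot\nabla v\in W^{1,2}$ and
\begin{equation}\label{he}
\nabla(\nabla u\cdot\nabla v)=\Hess u(\nabla v)+\Hess v(\nabla u).
\end{equation}
We fix a countable $\mathbb Q$-vector space $\D\subset\{u\in\Test:\Delta u\in L^\infty\}$ which is dense in $D(\Delta)$ for the graph norm.

Sobolev functions are identified with their quasi-continuous representatives. An almost everywhere inequality between such functions holds quasi everywhere (q.e.), that is, outside a set of zero $2$-capacity. Convergence in $W^{1,2}$ implies q.e.\ convergence of a subsequence. At q.e.\ $x$ the numbers $\nabla u\cdot\nabla v(x)$, $u,v\in\D$, define a Hilbert space $T_x$ in which $\{\nabla u(x):u\in\D\}$ is dense. Every $v\in\Test$ has a gradient $\nabla v(x)\in T_x$ for q.e.\ $x$. These spaces are the fibres of the capacitary tangent module of \cite{DGP}.

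For a vector field $b$ we write $Bv=b\cdot\nabla v$. The next definition is Gigli's distributional definition of the covariant derivative \cite{Gi}, with a measure on the left hand side.

{\bf Definition.} {\it A field $b\in L^2(TX)$ has bounded variation if there are a finite Borel measure $\mu$ vanishing on sets of zero capacity and a measurable field of operators $M(x):T_x\to T_x$ of operator norm $|M|\le1$ such that, for all $g,u,v\in\Test$,}
\begin{equation}\label{bv}
\int g\,M\nabla u\cdot\nabla v\,d\mu=-\int\big(Bv\,\dv(g\nabla u)+g\Hess v(\nabla u,b)\big)\,dm .
\end{equation}

Thus $M\mu$ plays the role of $\nabla b$. Approximating $g$ by $P_tg$ extends (\ref{bv}) to $g\in W^{1,2}\cap L^\infty$, and Lipschitz cut-offs then extend it to $g=1$. From now on $b$ has bounded variation and $\dv b\in\B$. We put
\[
\|b\|_*=\|b\|_2+\|\dv b\|_2+\|\dv b\|_\infty+\mu(X).
\]
From (\ref{he}), (\ref{bv}) and an integration by parts we get, for $u,v\in\Test$ and for $g\in\Test$ or $g=1$,
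\begin{align}
\int(M+M^T)\nabla u\cdot\nabla v\,d\mu&=\int\big(\dv b\;\nabla u\cdot\nabla v-\Delta u\,Bv-\Delta v\,Bu\big)dm,\label{sym}\\
\int g\,M\nabla u\cdot\nabla v\,d\mu&=\int\big(\dv(gb)\,\nabla u\cdot\nabla v-\dv(g\nabla u)\,Bv+g\Hess u(b,\nabla v)\big)dm.\label{br}
\end{align}

Below, $c$ denotes constants which may depend on the auxiliary data ($u,\varphi,L,\lambda,\delta$ and bounds for $f,g$ in $\B$), but not on $\ve$ or $b$.

\annsubsection{A segment inequality along the heat flow}

For $f,g\in\B$ and $\ve>0$ let
\[
\Lambda_s(g,f)=\int P_sg\;BP_{\ve-s}f=-\int P_{\ve-s}f\;\dv(P_sg\;b).
\]
The first expression is used for $0\le s<\ve$ and the second for $0<s\le\ve$. The resulting function of $s$ is continuous on $[0,\ve]$.

{\bf Proposition.} {\it Let $\mathcal K\subset\B$ be compact in $L^2$ and bounded in $L^\infty$. For $f,g\in\mathcal K$ and $0\le s_1<s_2\le\ve$,
\begin{equation}\label{seg}
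|\Lambda_{s_1}(g,f)-\Lambda_{s_2}(g,f)|\le\int_{s_1}^{s_2}\!\!\int\big|(M+M^T)\nabla P_sg\cdot\nabla P_{\ve-s}f\big|\,d\mu\,ds+o(1).
\end{equation}
The error tends to $0$ with $\ve$, uniformly in $f,g,s_1,s_2$, and is at most $c\|\dv b\|_\infty$.}

{\it Proof.} Put $u=P_sg$ and $v=P_{\ve-s}f$. For $0<s<\ve$ these are test functions, and (\ref{sym}) gives
\begin{align*}
\frac d{ds}\Lambda_s&=\int\big(\Delta u\,Bv+\Delta v\,\dv(ub)\big)dm\\
&=-\int(M+M^T)\nabla u\cdot\nabla v\,d\mu+\int\dv b\,\big(\nabla u\cdot\nabla v+u\Delta v\big)dm .
\end{align*}
We have to estimate the time integral of the last term. By (\ref{sp}) and $\int_0^\ve(s(\ve-s))^{-1/2}ds=\pi$, the part containing $\nabla u\cdot\nabla v$ contributes $o(1)$. On the half $s\le\ve/2$ so does $u\Delta v$, because $\ve\|\Delta v\|_2=o(1)$ there.

This bound degenerates on the other half, where we exchange the endpoints by writing
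\[
u\Delta v=v\Delta u-\partial_s(uv).
\]
For $s\ge\ve/2$ we have $\ve\|\Delta u\|_2=o(1)$. The total derivative contributes $o(1)$ since $uv\to gf$ in $L^1$, uniformly. Each of these errors is at most $C\|\dv b\|_\infty\|f\|_2\|g\|_2$. \hfill$\Box$

Until the end of 3.5 we fix a Lipschitz function $\varphi$ with bounded support and $f,g\in\B$ with $|f|\le1$ and $|g|\le|\varphi|$. For a symmetric operator $Q:L^2\to W^{1,2}$ we define the commutator
\[
\Com(Q)=\int\big(g\,BQf+f\,BQg+fg\dv b\big)dm .
\]
Then $\Com(P_\ve)=\Lambda_0(g,f)-\Lambda_\ve(g,f)+\int f(g-P_\ve g)\dv b$. Hence (\ref{be}) and (\ref{seg}) give $|\Com(P_\ve)|\le c\|b\|_*$.

To localize, suppose that $g_\ve\in\B$ satisfies $|g_\ve|\le|\varphi|+o(1)$ uniformly on $X$. By (\ref{be}) and the pointwise convergence $P_s\varphi^2\to\varphi^2$,
\begin{equation}\label{loc}
|P_sg_\ve|+\sqrt s\,|\nabla P_sg_\ve|\le C|\varphi|+o(1)\qquad\mu\mbox{-a.e.},\quad 0<s\le\ve .
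\end{equation}
Here $o(1)$ is a bounded function, independent of $s$, which tends to $0$ in $L^1(\mu)$.

\annsubsection{Gradient flows and the heat flow}

Let $u\in\D$, $W=\nabla u$ and $Dv=W\cdot\nabla v$. By the Sobolev theory (\cite{AT}, cf.\ \cite[Section 2]{GR}), $W$ generates a group $(\Phi_r)_{r\in\R}$ of almost everywhere defined maps with the following properties. One has $d(\Phi_rx,x)\le c|r|$ and $(\Phi_r)_*m=J_rm$ with $|\log J_r|\le c|r|$. For $v\in W^{1,2}$ the curve $r\mapsto v\circ\Phi_r$ is $C^1$ in $L^2$, with derivative $(Dv)\circ\Phi_r$.

Let $S_ra=J_r\,a\circ\Phi_{-r}$ be the density of $(\Phi_r)_*(am)$. This is a strongly continuous group on $L^2$, and
\begin{equation}\label{ce}
\frac d{dr}\int v\,S_ra=\int Dv\;S_ra\qquad(v\in W^{1,2},\ a\in L^2).
\end{equation}
For $a\in\B$ we define $P_t\dv(aW)\in L^2$ by duality, and we put
\[
R_ta=DP_ta-P_t\dv(aW)\in W^{1,2}.
\]
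Part (a) of the following lemma is a form of the commutator estimate of \cite{AT}.

{\bf Lemma.} {\it Let $a\in\B$ and $|r|\le1$.}

{\it (a) $\|R_ta\|_2\le c\|a\|_\infty$. For fixed $h\in L^2$ one has $\int hR_ta=-\int ha\Delta u+o(1)$ as $t\to0$, uniformly in $|a|\le1$.}

{\it (b) $\int_{\delta\ve}^\ve\|\nabla R_sa\|_2^2\,ds\le c\|a\|_\infty^2$ for each fixed $\delta\in(0,1)$.}

{\it (c) $\|P_tS_ra-S_rP_ta\|_2\le c|r|(\|a\|_2+\|a\|_\infty)$, and $\|S_r^*-S_{-r}\|_{L^2\to L^2}\le c|r|$.}

{\it Proof.} Let $|a|\le1$ and $e_s=R_sa$. For $v\in\Test$, an integration by parts and (\ref{he}) give
\begin{align*}
\int\big(v\,\partial_se_s+\nabla v\cdot\nabla e_s\big)
&=\int\big(v\,D\Delta P_sa+\nabla v\cdot\nabla DP_sa\big)\\
&=\int\big(2\Hess u(\nabla v,\nabla P_sa)+v\,\nabla\Delta u\cdot\nabla P_sa\big).
\end{align*}
By (\ref{be}) the last integral is at most $cs^{-1/2}(\|\nabla v\|_2+\|v\|_2)$ in absolute value, so the identity extends to $v\in W^{1,2}$. Take $v=P_{t-s}h$. Since $\int e_sP_{t-s}h\to-\int a\Delta u\,P_th$ as $s\to0$, we obtain
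\[
\Big|\int hR_ta+\int a\Delta u\,P_th\Big|\le c\int_0^t\big(\|\nabla P_{t-s}h\|_2+\|h\|_2\big)\frac{ds}{\sqrt s}.
\]
Together with (\ref{sp}) this proves (a). Taking $v=e_s$ and using (a) gives $\|\nabla e_s\|_2^2\le c/s-\frac d{ds}\|e_s\|_2^2$, which proves (b).

By (\ref{ce}), the curve $a_r=P_tS_ra$ is $C^1$ in $L^2$ and satisfies
\begin{equation}\label{dr}
\partial_ra_r=-Da_r+R_tS_ra .
\end{equation}
Thus $\partial_r(a_r\circ\Phi_r)=(R_tS_ra)\circ\Phi_r$, and (a) gives $\|a_r-a_0\circ\Phi_{-r}\|_2\le c|r|$. Both claims in (c) now follow from $|J_r-1|\le c|r|$ and $S_r^*a=a\circ\Phi_r$. \hfill$\Box$

\annsubsection{Points without shear}

{\bf Definition.} {\it We call $x$ a shear point if $M(x)$ has rank at most one and $M(x)^2=0$. The set of shear points is denoted by $\Sigma$, and $\nu$ is the restriction of $\mu$ to $X\setminus\Sigma$.}

We write $P_t\nu\in L^1$ for the density of the heat flow of the measure $\nu$.

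{\bf Lemma.} {\it For every $\lambda>1$ one has $\|P_{\lambda t}\nu-P_t\nu\|_1\to0$ as $t\to0$.}

{\it Proof.} For $\sigma=\mu$ or $\sigma=m$ and a $\sigma$-integrable field $Y$, put
\[
\omega_t(Y\sigma)=\sup\Big\{\sqrt t\,\Big|\int Y\cdot\nabla P_ta\,d\sigma\Big|:\ a\in\B,\ |a|\le1\Big\}.
\]
By (\ref{be}) this is at most $C\int|Y|d\sigma$. Fields with integrable divergence are dense in $L^1(TX)$, so $\omega_t(Zm)\to0$ for every $Z\in L^1(TX)$.

Let $u\in\D$, and let $\psi$ be either $1$ or a Lipschitz function with bounded support. Put $h=\psi Bu\in L^2$. Then (\ref{bv}) says that
\begin{equation}\label{h}
-\int h\dv(q\nabla v)\,dm=\int q\,Y\cdot\nabla v\,d\mu+\int q\,Z\cdot\nabla v\,dm
\end{equation}
for $v\in\Test$ and for $q\in W^{1,2}\cap L^\infty$ or $q=1$, where
\[
Y=\psi M^T\nabla u,\qquad Z=\psi\Hess u(b)+Bu\,\nabla\psi\in L^1(TX).
\]

{\it Step 1: $\omega_t(V\mu)\to0$ for every $\mu$-integrable field $V$ vanishing on $\Sigma$.} Call a bounded field $V$ regular if there is $Z'\in L^1(TX)$ with
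\[
\int V\cdot\nabla v\,d\mu=\int Z'\cdot\nabla v\,dm\qquad\mbox{for all }v\in\Test .
\]
In that case, for $q\in\Test$, the Leibniz rule gives
\[
\int qV\cdot\nabla v\,d\mu=\int qZ'\cdot\nabla v\,dm+O(\|v\|_\infty),
\]
and therefore $\omega_t(qV\mu)\to0$.

There are two families of regular fields. First, $M\nabla u$ is regular, by (\ref{br}) with $g=1$. Second, let $\psi=1$, $u_1,u_2\in\D$ and $W_i=\nabla u_i$. By (\ref{he}),
\begin{align*}
\dv\big((W_2\cdot\nabla v)W_1&-(W_1\cdot\nabla v)W_2\big)\\
&=\big(\Hess u_2(W_1)-\Hess u_1(W_2)+\Delta u_1\,W_2-\Delta u_2\,W_1\big)\cdot\nabla v .
\end{align*}
The bracket on the right is in $L^2(TX)$. So (\ref{h}) shows that $(W_1\cdot Y)W_2-(W_2\cdot Y)W_1$ is regular for $Y=M^T\nabla u$. Where $Y(x)\ne0$, these vectors span a dense subspace of $Y(x)^\perp$.

Suppose that a unit vector $n\in T_x$ is orthogonal to the values of both families at $x$. The second family forces the range of $M(x)^T$ to lie in $\R n$, so that $M(x)\xi=(n\cdot\xi)\eta$ for some $\eta\in T_x$. The first family forces $\eta\cdot n=0$. Hence $x\in\Sigma$.

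It follows that countably many regular fields span a dense subspace of $T_x$ at $\mu$-a.e.\ $x\notin\Sigma$. Since $\Test$ is dense in $L^1(\mu)$, every $V$ as in the claim is an $L^1(\mu)$-limit of finite sums $\sum q_iV_i$ with $q_i\in\Test$ and $V_i$ regular. This proves Step 1.

{\it Step 2.} Let $\psi$ have bounded support. Take $u'\in\D$, and let $W$, $D$, $R_t$ be the objects of 3.3 for $u'$. Consider the signed measure $\kappa=(W\cdot Y)\mu+(W\cdot Z)m$. For $a\in\B$ with $|a|\le1$, formula (\ref{h}) gives
\[
\int(P_{\lambda t}a-P_ta)\,d\kappa=-\int h\,D(P_{\lambda t}-P_t)a-\int a\,(P_{\lambda t}-P_t)(h\Delta u') .
\]
The last term is $o(1)$ uniformly in $a$, because $h\Delta u'\in L^1$.

Put $a'=P_{t/2}a$ and $k=\dv(a'W)$, so that $k\in\B$ and $\|k\|_\infty\le c/\sqrt t$. Put also $\tau_1=t/2$ and $\tau_2=\lambda t-t/2$. We have $DP_\tau a'=P_\tau k+R_\tau a'$. By part (a) of the lemma in 3.3, $\int h(R_{\tau_2}a'-R_{\tau_1}a')=o(1)$ uniformly in $a$. Up to $o(1)$ we are therefore left with
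\[
-\int_{\tau_1}^{\tau_2}\!\!\int h\,\Delta P_sk\,dm\,ds
=\int_{\tau_1}^{\tau_2}\Big(\int Y\cdot\nabla P_sk\,d\mu+\int Z\cdot\nabla P_sk\,dm\Big)ds ,
\]
where we used (\ref{h}) with $q=1$. In absolute value this is at most $c\sup_{s\le\lambda t}(\omega_s(Y\mu)+\omega_s(Zm))$, with $c$ independent of $\psi$. We apply Step 1 to the part of $Y$ outside $\Sigma$. The absolutely continuous summand of $\kappa$ is negligible by the strong continuity of $P_t$ in $L^1$. With $\theta=M\nabla u'\cdot\nabla u$ we obtain
\[
\limsup_{t\to0}\big\|(P_{\lambda t}-P_t)(\psi\theta\mu)\big\|_1\le c\int_\Sigma|\psi|\,d\mu .
\]
By density in $L^1(\mu)$ this holds for all bounded Borel $\psi$. Hence the assertion of the lemma is true for the restriction of $\mu$ to any Borel set $E\subset X\setminus\Sigma$ on which $|\theta|$ is bounded away from $0$. Outside $\Sigma$ we have $M\ne0$, so countably many disjoint sets of this kind, for various $u,u'\in\D$, exhaust $\nu$. \hfill$\Box$

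{\bf Proposition.} {\it For $\lambda>1$ let $Q_\ve=\frac1{\log\lambda}\int_\ve^{\lambda\ve}P_\tau\frac{d\tau}\tau$. Then $|\Com(Q_\ve)|\le c\|b\|_*$ and}
\begin{equation}\label{flat}
\limsup_{\ve\to0}|\Com(Q_\ve)|\le C\int_\Sigma|\varphi|\,d\mu+\frac{C\|\varphi\|_\infty\mu(X)}{\sqrt{\log\lambda}} .
\end{equation}

{\it Proof.} The first bound follows from 3.2. For the second we claim that
\begin{equation}\label{sq}
\limsup_{t\to0}\int_t^{\lambda t}\!\!\int|\nabla P_rf|^2d\nu\,dr\le C\nu(X).
\end{equation}
Indeed, $q_r=|\nabla P_{r/2}f|^2$ satisfies $q_r\le C/r$ and $|\nabla P_rf|^2\le CP_{r/2}q_r$ q.e. Replacing $P_{r/2}$ by $P_{\lambda t-r/2}$ changes the double integral by at most
\[
C\int_t^{\lambda t}\|P_{r/2}\nu-P_{\lambda t-r/2}\nu\|_1\frac{dr}r .
\]
This tends to $0$ by the lemma and dominated convergence in the variable $r/t$. The last inequality in (\ref{be}) gives $\int_t^{\lambda t}P_{\lambda t-r/2}\,q_r\,dr\le1$, and this holds everywhere by continuity. So (\ref{sq}) follows.

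Now apply (\ref{seg}) to $P_\tau$. On $\Sigma$ we use (\ref{loc}), and on its complement we substitute $\tau-s=\alpha\tau$. This gives
\[
|\Com(P_\tau)|\le C\int_\Sigma|\varphi|\,d\mu
+C\|\varphi\|_\infty\int_0^1\!\!\int\sqrt{\alpha\tau}\,|\nabla P_{\alpha\tau}f|\,d\nu\,\frac{d\alpha}{\sqrt{\alpha(1-\alpha)}}+o(1).
\]
The inner integral is at most $C\nu(X)$. For fixed $\alpha$, the Cauchy--Schwarz inequality and (\ref{sq}) show that its logarithmic mean over $\tau\in[\ve,\lambda\ve]$ has upper limit at most $C\nu(X)/\sqrt{\log\lambda}$. Fatou's lemma in $\alpha$ completes the proof. \hfill$\Box$

\annsubsection{Shear points}

Here we need to pass from estimates in $L^2(m)$ to estimates for $\mu$.

{\bf Lemma.} {\it For every $\eta>0$ there is a constant $c_{\eta,\mu}$ such that}
\[
\int\min(|v|,1)\,d\mu\le\eta\,(1+\|\nabla v\|_2)+c_{\eta,\mu}\|v\|_2\qquad(v\in W^{1,2}).
\]

{\it Proof.} Otherwise there are $v_j\ge0$, bounded in $W^{1,2}$ and tending to $0$ in $L^2$, with $\int\min(v_j,1)d\mu\ge\eta$. By Mazur's lemma, suitable convex combinations of the $v_j$ tend to $0$ in $W^{1,2}$. A subsequence of these tends to $0$ q.e., hence $\mu$-a.e. By concavity the combinations obey the same lower bound, which contradicts dominated convergence. \hfill$\Box$

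Fix $u\in\D$, use the notation of 3.3, and let $L\ge2$. Fix once and for all a smooth even probability density $\vartheta$ supported in $[-1,1]$. We put
\[
\ell=L\sqrt\ve,\qquad A=\int\vartheta(r)S_{\ell r}\,dr,\qquad Q_\ve=P_{\ve/2}A^*AP_{\ve/2}.
\]
Let $E_W=|M-(W\otimes W)M|$, where $(W\otimes W)\xi=(W\cdot\xi)W$.

{\bf Proposition.} {\it For small $\ve$ one has $|\Com(Q_\ve)|\le c\|b\|_*$, and}
\begin{equation}\label{shear}
\limsup_{\ve\to0}|\Com(Q_\ve)|\le C\int|\varphi|\Big(\frac{1+|W|}L+E_W+L^2|MW|\Big)d\mu .
\end{equation}

{\it Proof.} Put $\delta=L^{-2}$. Let $\mathcal K$ be the closed convex hull of $\{S_rf,S_rg:|r|\le1\}$, which is compact in $L^2$ and bounded in $L^\infty$. For small $\ve$, $|r|\le2\ell$ and $j\le2$, the functions $S_rA^jf$ and $S_rA^jg$ belong to $\mathcal K$. They are bounded by $1+c\ell$ and $|\varphi|+c\ell$ respectively, so (\ref{loc}) applies to the latter. All the integrated error terms below are bounded by $c\|b\|_*$, as one reads off from their estimates. This gives the first assertion.

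{\it Step 1: Reduction to $\Lambda$.} Part (c) of the lemma in 3.3 and the evenness of $\vartheta$ give
\[
Q_\ve f=P_\ve A^2f+P_{\ve/2}e,\qquad\|e\|_2\le c\sqrt\ve .
\]
By (\ref{sp}), $|\int gb\cdot\nabla P_{\ve/2}e|\le c\|gb\|_2$. This integral even tends to $0$, because the fixed field $gb$ can be approximated in $L^2(TX)$ by fields with divergence in $L^2$. The same applies to $Q_\ve g$. Hence
\begin{equation}\label{red}
\Com(Q_\ve)=\Lambda_0(g,A^2f)-\Lambda_\ve(A^2g,f)+o(1).
\end{equation}
We connect these two terms through the chain
\begin{align*}
\Lambda_0(g,A^2f)&\ \to\ \Lambda_{\delta\ve}(g,A^2f)\ \to\ \Lambda_{\delta\ve}(Ag,Af)\ \to\ \Lambda_{\ve-\delta\ve}(Ag,Af)\\
&\ \to\ \Lambda_{\ve-\delta\ve}(A^2g,f)\ \to\ \Lambda_\ve(A^2g,f),
\end{align*}
which is symmetric under exchange of the endpoints. By (\ref{seg}), (\ref{be}) and (\ref{loc}), the first and last links each cost at most $C\sqrt\delta\int|\varphi|d\mu+o(1)$.

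{\it Step 2: The second and fourth links.} Let $s\in\{\delta\ve,\ve-\delta\ve\}$, $g'\in\{g,Ag\}$, $f'\in\{f,Af\}$ and $|r_0|\le\ell$. For $r$ between $0$ and $r_0$ put
\[
g_r=P_sS_rg',\qquad f_r=P_{\ve-s}S_{r-r_0}f' .
\]
These are test functions. By (\ref{dr}), part (a) of the lemma in 3.3, and (\ref{br}),
\begin{align*}
\frac d{dr}\int g_r\,Bf_r&=\int\big(\partial_rg_r\,Bf_r-\dv(g_rb)\,\partial_rf_r\big)dm\\
&=\int\big(\dv(g_rb)\,Df_r-Dg_r\,Bf_r\big)dm+{\rm err}\\
&=\int g_r\,MW\cdot\nabla f_r\,d\mu+{\rm err},
\end{align*}
where in both places
\[
|{\rm err}|\le c\,\big\|\,|b|\,(|\nabla f_r|+|\nabla g_r|)\big\|_2+c\,\|\dv b\|_2 .
\]
The function $\sqrt\ve(|\nabla f_r|+|\nabla g_r|)$ is bounded by $c$, and by (\ref{sp}) it tends to $0$ in $L^2$, uniformly in $r$ and $r_0$. Since $|b|\in L^2$, it follows that $\ell\cdot{\rm err}=o(1)$.

Moreover $|\nabla f_r|\le C/\sqrt{\delta\ve}$ and $\ell/\sqrt{\delta\ve}=L^2$. Integrating from $0$ to $r_0$ and using (\ref{loc}), we get
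\[
|\Lambda_s(S_{r_0}g',f')-\Lambda_s(g',S_{-r_0}f')|\le CL^2\int|\varphi||MW|\,d\mu+o(1).
\]
Averaging over $r_0$ with the even density $\vartheta$ gives the same bound for $|\Lambda_s(Ag',f')-\Lambda_s(g',Af')|$. This covers both links.

{\it Step 3: The middle link.} For $\xi,\zeta\in T_x$ we have
\[
|M\xi\cdot\zeta|\le|\xi|\,\big(|W|\,|W\cdot\zeta|+E_W|\zeta|\big).
\]
With $v=P_sAg$ and $w=P_{\ve-s}Af$, the integrand in (\ref{seg}) is therefore at most
\begin{equation}\label{mid}
|W|\big(|\nabla v|\,|Dw|+|\nabla w|\,|Dv|\big)+2E_W|\nabla v|\,|\nabla w| .
\end{equation}
The last summand contributes at most $C\int|\varphi|E_W\,d\mu+o(1)$.

For the other two, let $a=f$ or $a=g$. By (\ref{ce}),
\[
k_a:=\dv(Aa\;W)=\ell^{-1}\int\vartheta'(r)S_{\ell r}a\,dr .
\]
Thus $|k_f|\le C/\ell$ and $|k_g|\le C(|\varphi|+c\ell)/\ell$. Furthermore
\[
DP_\tau Aa=P_\tau k_a+R_\tau Aa\qquad\mbox{q.e.}
\]
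By (\ref{be}) and (\ref{loc}), the terms $P_\tau k_a$ contribute at most $CL^{-1}\int|\varphi||W|\,d\mu+o(1)$ to the integral of (\ref{mid}).

On the middle interval $|\nabla v|+|\nabla w|\le c/\sqrt\ve$. So the terms $R_\tau Aa$ contribute at most a constant $c$ times the sum, over $a=f,g$, of
\[
I_\ve=\frac1\ve\int_{\delta\ve}^\ve\!\!\int\sqrt\ve\,|R_\tau Aa|\,d\mu\,d\tau .
\]
The integrand is bounded by $c$, since $\sqrt\ve\,DP_\tau Aa$ and $\sqrt\ve\,P_\tau k_a$ are. In particular $I_\ve\le c\,\mu(X)$. We apply the lemma above to $\sqrt\ve\,R_\tau Aa$, and then parts (a) and (b) of the lemma in 3.3. For every $\eta>0$ this gives
\[
I_\ve\le c\,\eta\Big(1+\Big(\int_{\delta\ve}^\ve\|\nabla R_\tau Aa\|_2^2\,d\tau\Big)^{1/2}\Big)+c\,c_{\eta,\mu}\sqrt\ve
\le c\,\eta+c\,c_{\eta,\mu}\sqrt\ve .
\]
Hence $I_\ve\to0$. Adding the five links and using (\ref{red}) proves (\ref{shear}). \hfill$\Box$

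\annsubsection{Uniqueness and regular flows}

Let $(b_t)_{t\in[0,T]}$ be a measurable family in $L^2(TX)$. A {\it solution of the continuity equation} is a weakly continuous curve $t\mapsto\rho_t\in L^2$, bounded in $L^2\cap L^\infty$, such that
\[
\int v\rho_t-\int v\rho_0=\int_0^t\!\!\int\rho_s\,b_s\cdot\nabla v\,dm\,ds\qquad(v\in W^{1,2},\ t\in[0,T]).
\]

{\bf Theorem.} {\it Let $(X,d,m)$ be an $RCD(K,\infty)$ space. Assume that for a.e.\ $t$ the field $b_t$ has bounded variation and $\dv b_t\in L^2\cap L^\infty$, and that $\|b_t\|_*$ is bounded by an integrable function of $t$. Then every solution of the continuity equation satisfies
\begin{equation}\label{en}
\int\rho_t^2=\int\rho_0^2-\int_0^t\!\!\int\rho_s^2\,\dv b_s\,dm\,ds .
\end{equation}
In particular, a solution is determined by $\rho_0$.}

{\it Proof.} We may assume $|\rho|\le1$. Choose a countable $\mathbb Q$-vector space $\mathcal A$ of Lipschitz functions with bounded support which is dense in $L^1(\sigma)$ for every finite Borel measure $\sigma$. We let it contain the cut-offs $\varphi_j=\min(1,(j-d(o,\cdot))_+)$, $j\in\mathbb N$, for some $o\in X$.

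Let $\varphi\in\mathcal A$, and let $Q_\ve$ be one of the families of 3.4 or 3.5. In either case $Q_\ve$ tends strongly to the identity in $L^2$, and it has the form $P_{\ve/2}Q'P_{\ve/2}$ with $Q'$ bounded and symmetric. The curves $P_{\ve/2}\rho_t$ and $P_{\ve/2}(\varphi\rho_t)$ are absolutely continuous in $L^2$, by (\ref{sp}) and the equation. The product rule gives
\[
\frac d{dt}\int\varphi\rho_t\,Q_\ve\rho_t=\int\rho_t\,Q_\ve\rho_t\;b_t\cdot\nabla\varphi-\int\varphi\rho_t^2\dv b_t+\Com_t(Q_\ve),
\]
where $\Com_t$ is the commutator for $b=b_t$, $f=\rho_t$ and $g=\varphi\rho_t$. The right hand side is bounded by $c\|b_t\|_*$. Letting $\ve\to0$ shows that $t\mapsto\int\varphi\rho_t^2$ is absolutely continuous. So the defect
\[
F_t(\varphi)=\frac d{dt}\int\varphi\rho_t^2-\int\rho_t^2\,(b_t\cdot\nabla\varphi-\varphi\dv b_t)
\]
is defined for a.e.\ $t$, and it does not depend on the choice of $Q_\ve$. Fatou's lemma on arbitrary time intervals gives
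\[
|F_t(\varphi)|\le\limsup_{j\to\infty}|\Com_t(Q_{1/j})|\qquad\mbox{for a.e.\ }t .
\]

We use this for the countably many choices of $\varphi\in\mathcal A$, $u\in\D$ and integers $\lambda,L\ge2$. Fix $t$ outside the resulting null set, and let $\mu$, $M$, $\Sigma$ belong to $b_t$. Letting $\lambda\to\infty$ in (\ref{flat}) gives
\[
|F_t(\varphi)|\le C\int_\Sigma|\varphi|\,d\mu .
\]
Since $F_t$ is $\mathbb Q$-linear on $\mathcal A$, there is $\beta\in L^\infty(\mu)$, vanishing outside $\Sigma$, with $F_t(\varphi)=\int\varphi\beta\,d\mu$. By (\ref{shear}) and the density of $\mathcal A$, at $\mu$-a.e.\ point we have
\[
|\beta|\le C\Big(\frac{1+|W|}L+E_W+L^2|MW|\Big)\qquad\mbox{for all }W=\nabla u,\ u\in\D,\ L\ge2 .
\]
The vectors $\nabla u(x)$ are dense in $T_x$, so this inequality holds at $x$ for every $W\in T_x$.

At a shear point with $M\neq0$, take for $W$ a unit vector spanning the range of $M$. If $M=0$, take $W=0$. In both cases $E_W=0$ and $MW=0$, and letting $L\to\infty$ gives $\beta=0$. Thus $F_t=0$ for a.e.\ $t$.

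Inserting $\varphi_j$, integrating in time and letting $j\to\infty$ yields (\ref{en}). Uniqueness follows by applying (\ref{en}) and Gronwall's lemma to the difference of two solutions. \hfill$\Box$

A {\it regular flow} of $(b_t)$ is a Borel map $\Psi:[0,T]\times X\to X$ with three properties. First, $(\Psi_t)_*m\le cm$ for all $t$ and some constant $c$. Second, for a.e.\ $x$ the curve $t\mapsto\Psi_t(x)$ is continuous and starts at $x$. Third, for each $v\in W^{1,2}$ and a.e.\ $x$, the function $t\mapsto v(\Psi_t(x))$ belongs to $W^{1,1}(0,T)$ and has derivative $(b_t\cdot\nabla v)(\Psi_t(x))$.

{\bf Corollary.} {\it Under the assumptions of the theorem, $(b_t)$ has a regular flow, and it is unique up to an $m$-negligible set of initial points.}

{\it Proof.} We use two results of \cite[Sections 4 and 8]{AT}. They apply when $|b|\in L^1_t(L^2)$ and $\dv b\in L^1_t(L^2\cap L^\infty)$, and they require no bound on the derivative of $b$. The first is that every nonnegative datum in $L^1\cap L^\infty$ has a nonnegative solution which is bounded in $L^1\cap L^\infty$. The second is that uniqueness of such solutions implies existence and uniqueness of the regular flow. The theorem provides this uniqueness on every subinterval of $[0,T]$. \hfill$\Box$

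{\it Examples.} On $\R^n$ the definition in 3.1 describes the square integrable fields whose derivative is a finite measure, and we obtain another proof of Ambrosio's theorem for this class.

On a general space, let $h\in BV(X)\cap L^\infty$. By \cite{BG}, the measure $|Dh|$ vanishes on sets of zero capacity, and there is a unit field $n_h$ with $\int h\dv V\,dm=-\int V\cdot n_h\,d|Dh|$ for bounded quasi-continuous fields $V$ with divergence in $L^2$. Hence $h\nabla u$ has bounded variation for $u\in\Test$, with derivative $\nabla u\otimes n_h\,|Dh|+h\Hess u\;m$. The theorem therefore applies to finite sums of such fields whose divergence lies in $L^2\cap L^\infty$. These include the discontinuous shears $h(x_1)\nabla u(x_2)$, with $\Delta u$ bounded, on a product of two spaces of finite measure.

{\it Remark.} On $\R^n$, Alberti's rank-one theorem \cite{Al} and the bound on the divergence imply that $\nu$ is absolutely continuous. A rank-one theorem for vector-valued BV functions is also known on $RCD(K,N)$ spaces with $N<\infty$ \cite{ABP}. The lemma in 3.4 is a weaker statement which holds in every dimension and suffices for uniqueness. We do not know whether $\nu\ll m$ when $N=\infty$.

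{\bf Acknowledgments.} Several ideas used here are due to others. The heat flow interpolation is from \cite{AT}, and its treatment by halves follows \cite{vR}. Smoothing preferentially along a shear goes back to Bouchut \cite{Bo} and Ambrosio \cite{Am}, and localizing the defect follows \cite{Am}. Step 1 in 3.4 is modelled on the decomposability bundle of \cite{AM} and the wave cone of \cite{DR}. On Euclidean space, Bru\`e, Colombo, De Philippis and Johansson \cite{BCDJ} have recently combined the commutator of \cite{AT} with square function estimates, and the averaging over scales in 3.4 is close in spirit to their work.

\end{document}
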